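\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newcommand\RE{\mathbb{R}}
\newcommand\B{\mathcal B}
\newcommand\D{\mathcal D}
\newcommand\FF{\mathcal F}
\newcommand\e{\mathbf e}
\newcommand\eps{\varepsilon}
\renewcommand\div{\mathop{\rm div}\nolimits}
\newcommand\tr{\mathop{\rm tr}\nolimits}
\newcommand\Res{\mathop{\rm Res}\nolimits}
\newcommand\supp{\mathop{\rm supp}\nolimits}
\newcommand\tn[1]{|\!|\!|#1|\!|\!|}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{problem}{Problem}
\newtheorem{ass}{Assumption}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title[Global weak solutions of the 3D Peskin problem]
{Global weak solutions and nonuniqueness for the three dimensional Peskin problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a closed Hookean membrane immersed in a three dimensional Stokes fluid. We prove that every smooth embedded configuration whose elastic force is not everywhere normal gives rise to infinitely many global weak solutions satisfying the energy identity, so that weak--strong uniqueness fails. For the remaining smooth embeddings we obtain global weak solutions with an arbitrarily small gain of energy.
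\end{abstract}
\maketitle

\section{Introduction}
\label{se:intro}

The Peskin problem describes a closed elastic membrane carried by the viscous flow which its own tension generates. It is the continuous model behind the immersed boundary method (see~\cite{Peskin}). In three dimensions, for a Stokes fluid and a Hookean membrane with reference surface $\B$, the position $X$, the velocity $u$ and the pressure $p$ satisfy
\[
-\Delta u+\nabla p=\int_\B\Delta_sX\,\delta(x-X(s,t))\,ds,\qquad
\div u=0,\qquad \partial_tX=u(X,t).
\]
Smooth solutions obey the energy identity
\begin{equation}
\label{eq:energy}
\frac12\int_\B|\nabla_sX(t)|^2+\int_0^t\!\int_{\RE^3}|\nabla u|^2
=\frac12\int_\B|\nabla_sX_0|^2.
\end{equation}

The analysis of the problem started in two dimensions with~\cite{LT,MRS}. In three dimensions, local well-posedness was proved in~\cite{GKMS} and extended to critical spaces in~\cite{CHN}, while global existence is known for small Lipschitz perturbations of a sphere~\cite{GHKMZ}. As observed in~\cite{GKMS}, the energy is supercritical, so that~\eqref{eq:energy} does not suffice to continue these solutions.

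It is then natural to look for a theory in the spirit of Leray. Do weak solutions with finite energy and dissipation exist globally for large data? Does the energy balance force them to agree with the classical solution? To our knowledge both questions were open. The closest results are two dimensional: global solutions in the energy class exist for a straight string~\cite{Tong} and for a circular one~\cite{TW}, and the latter paper also treats regular strings under a medium size condition on the shape. Existence theories for weak solutions with thin structures, such as~\cite{LR,KSS}, use a bending energy, which is absent here.

In this paper we show that the answer to the first question is positive and the answer to the second one is negative. More precisely, let $X_0$ be a smooth embedding such that $\Delta_sX_0$ is not everywhere normal to the membrane. If $\B$ is the sphere, this just means that $X_0$ is not conformal. Then there are infinitely many global weak solutions, continuous in time with values in the energy space, which satisfy~\eqref{eq:energy} for every $t$ (see Theorem~\ref{th:main}). No smallness is required and there is no external force. For the exceptional data we prove global existence with an arbitrarily small excess in~\eqref{eq:energy}. The situation differs from that of two viscous fluids with surface tension, where weak--strong uniqueness holds~\cite{FH}.

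The proof is by convex integration, organized around subsolutions as in~\cite{DLS}. As in the schemes of~\cite{EPP,GS} for magnetohydrodynamics, all perturbations are volume preserving flows, so that the transport equation is kept exact. Three constructions are needed.

The first one is a time advancing scheme, which gives smooth motions for all times with a uniformly small residual. In each step the force is spread and the velocity is interpolated by adjoint operators at the same frozen configuration, so that the coupling terms cancel in the energy balance. We take this device from~\cite{NFGK,BCG}. We add to it a small rate independent dissipation and a mollification length which adapts to the strain.

The second construction lowers the elastic energy, at almost no viscous cost, by letting the membrane slide along itself. It uses the compression waves of~\cite{MM}, which are known to make the $H^{1/2}$ geodesic distance between diffeomorphisms vanish (see~\cite{BBHM}, and also~\cite{BHP}). Here we also have to control the elastic stress while the wave passes.

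The third construction spends the energy saved in this way on thin spikes, which act as cables and cancel the residual. The approximation of a stress by finitely many bars is familiar from the theory of Michell trusses~\cite{BGS}.

Section~\ref{se:pb} contains the weak formulation and Section~\ref{se:relax} its relaxation. The three constructions are carried out in Sections~\ref{se:time}, \ref{se:slide} and~\ref{se:spikes}, and they are combined in Section~\ref{se:main}.

\section{Problem setting}
\label{se:pb}

We first define weak solutions, and then the norm in which the balance of forces will be measured.

\subsection{Weak formulation}
Let $\B$ be a smooth closed connected Riemannian surface, with gradient $\nabla_s$ and Laplacian $\Delta_s$. We write $(\cdot,\cdot)$ and $\|\cdot\|_0$ for the scalar product and the norm of $L^2(\RE^3)$, and add the subscript $\B$ for $L^2(\B)$. Matrices carry the Frobenius norm, and $Dv=(\nabla v+\nabla v^\top)/2$. We set
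\[
\gathered
\D=\{\varphi\in C_c^\infty(\RE^3)^3:\div\varphi=0\},\qquad
E(X)=\tfrac12\|\nabla_sX\|_{0,\B}^2,\\
V=\{v\in L^6(\RE^3)^3:\nabla v\in L^2,\ \div v=0\},\qquad\|v\|_V=\|\nabla v\|_0.
\endgathered
\]
The following is the usual variational form of the equations (see~\cite{BGHP}), posed in the energy class.

\begin{problem}
\label{pb:weak}
Given a smooth embedding $X_0:\B\to\RE^3$, find $u\in L^2(0,\infty;V)$ and $X\in C([0,\infty);H^1(\B)^3)$, with $X(0)=X_0$ and $\partial_tX\in L^1(\B\times(0,T))^3$ for all $T$, such that for almost every $t>0$
\begin{subequations}
\begin{alignat}{2}
&(\nabla u(t),\nabla\varphi)+(\nabla_sX(t),\nabla_s(\varphi\circ X(t)))_\B=0
&&\qquad\forall\varphi\in\D,\label{eq:stokes}\\
&\partial_tX(s,t)=u(X(s,t),t)&&\qquad\text{for a.e. }s\in\B.\label{eq:noslip}
\end{alignat}
\end{subequations}
\end{problem}

Equation~\eqref{eq:noslip} includes the requirement that $X(s,t)$ be a Lebesgue point of $u(t)$. The pressure is recovered as a distribution by de Rham's theorem. For the exact energy identity we shall need the following hypothesis.

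\begin{ass}
\label{ass}
At some point, $\Delta_sX_0$ is not normal to the surface $X_0(\B)$.
\end{ass}

\begin{remark}
This condition is open and dense among smooth embeddings. In a conformal coordinate $z$, it fails exactly when the Hopf differential $(\partial_zX_0\cdot\partial_zX_0)\,dz^2$ is holomorphic. On the sphere such a differential vanishes, so that only conformal maps are excluded.
\end{remark}

\subsection{Stresses and forces}
A \emph{stress} is a finite measure $\Sigma$ on $\RE^3$ with values in the symmetric matrices, and $|\Sigma|$ denotes its total mass. For a stress $\Sigma$ and a linear functional $F$ on $\D$ we define
\[
\gathered
\langle\Sigma\rangle(\varphi)=\int D\varphi:d\Sigma,\qquad
\|F\|_*=\sup\{|F(\varphi)|:\varphi\in\D,\ \|D\varphi\|_\infty\le1\},\\
\tn\Sigma=\|\langle\Sigma\rangle\|_*+|\tr\Sigma(\RE^3)|\le3|\Sigma|.
\endgathered
\]
Let $N$ be a compact Riemannian curve or surface, possibly with boundary. The stress $\Sigma_f$ of a map $f:N\to\RE^3$ is the image under $f$ of the measure $\nabla f\nabla f^\top d\mathrm{vol}_N$, and we put $F_f=\langle\Sigma_f\rangle$. Notice that $\tr\Sigma_X(\RE^3)=2E(X)$. With
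\[
A_u(\varphi)=(\nabla u,\nabla\varphi),\qquad\Res(X,u)=A_u+F_X,
\]
equation~\eqref{eq:stokes} becomes $\Res(X,u)=0$.

Let $S_h$ be the convolution with a standard radial mollifier of radius $h$. We denote by $\FF$ the space of all $F$ such that $\|F\|_*<\infty$ and $\|F\circ S_h-F\|_*\to0$ as $h\to0$.

\begin{lemma}
\label{le:norm}
The following properties hold.
\begin{enumerate}[\rm(a)]
\item For smooth $X$ we have $F_X\in\FF$ and $\|F_X-F_X\circ S_h^2\|_*\le C_1h\|\Delta_sX\|_{L^1(\B)}$, with a universal constant $C_1$.
\item If $f_n\to f$ in $C^2(N)$ and the corresponding metrics on $N$ converge in $C^1$, then $\tn{\Sigma_{f_n}-\Sigma_f}\to0$.
\item If $R\in L^1$ then $\langle R\rangle\in\FF$. If $\|F\|_*<\infty$ then $F\circ S_h\in\FF$.
\item Given $F\in\FF$ and $\eps>0$, there is a continuous symmetric field $R$ with compact support such that $\|F-\langle R\rangle\|_*\le\eps$ and $\|R\|_{L^1}\le\|F\|_*$.
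\end{enumerate}
\end{lemma}

\begin{proof}
By Korn's inequality in $W^{1,6}$ and Morrey's embedding, on any ball there is an infinitesimal rigid motion $\varphi_0$ with $\|\varphi-\varphi_0\|_{C^{1/2}}\le C\|D\varphi\|_\infty$. Moreover
\begin{equation}
\label{eq:parts}
F_f(\varphi)=\int_{\partial N}\partial_\nu f\cdot\varphi(f)-\int_N\Delta f\cdot\varphi(f).
\end{equation}
Since $S_h\varphi_0=\varphi_0$, scaling gives $\|\varphi-S_h\varphi\|_\infty\le Ch\|D\varphi\|_\infty$, and (a) follows. Since $D\varphi_0=0$, we may replace $\varphi$ by $\varphi-\varphi_0$ in~\eqref{eq:parts}. The H\"older bound on a ball containing all the images then gives (b).

The first claim in (c) follows from $S_hR\to R$ in $L^1$. If $\|F\|_*<\infty$, the theorems of Hahn--Banach and Riesz give $F=\langle\Sigma\rangle$ with $|\Sigma|=\|F\|_*$. Hence $F\circ S_h=\langle S_h\Sigma\rangle$, where $S_h\Sigma$ is smooth and has $L^1$ norm at most $\|F\|_*$. This proves the second claim, and (d) follows by taking $h$ small and cutting off $S_h\Sigma$.
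\end{proof}

\section{Relaxed formulation}
\label{se:relax}

In this section we allow for an error in the balance of forces, while keeping the no-slip condition exact.

A field $u\in V$ is \emph{admissible} if it is smooth, bounded together with all its derivatives, and $A_u\in\FF$. A \emph{smooth motion} on a time interval is a pair of smooth maps $(X,u)$ with the following properties: each $X(t)$ is an embedding of $\B$; each $u(t)$ is admissible, with bounds locally uniform in $t$; the maps $t\mapsto u(t)\in V$ and $t\mapsto A_{u(t)}\in\FF$ are continuous; and $\partial_tX=u(X,t)$. Along a smooth motion the residual is continuous with values in $\FF$, by Lemma~\ref{le:norm}, and
\begin{equation}
\label{eq:dE}
\frac d{dt}E(X(t))=F_{X(t)}(u(t)).
\end{equation}

\begin{problem}
\label{pb:sub}
Given $X_0$ and a bounded continuous function $e$ on $[0,\infty)$ with $e(0)=E(X_0)$, find a smooth motion $(X,u)$ on $(0,\infty)$ such that $X(t)\to X_0$ in $L^2(\B)$ as $t\to0$, $\partial_tX$ is integrable on $\B\times(0,1)$, and the functions
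\[
g(t)=e(t)-E(X(t))-\int_0^t\|\nabla u\|_0^2,\qquad r(t)=\|\Res(X(t),u(t))\|_*
\]
satisfy
\begin{equation}
\label{eq:sub}
\inf_{t\ge t_0}\,(g(t)-3r(t))>0\qquad\forall t_0>0.
\end{equation}
\end{problem}

Solutions of Problem~\ref{pb:sub} will be called \emph{subsolutions}.

Smooth motions will always be modified in the same way. Let $\Psi_t$ be the flow of $u$, and let $\hat X(t)$ be embeddings which move with a smooth, compactly supported, divergence free field $\hat w$. Then $Y=\Psi_t\circ\hat X$ moves with $u+w$, where
\[
w=(\Psi_t)_*\hat w=(\nabla\Psi_t\,\hat w)\circ\Psi_t^{-1}.
\]
The field $w(t)$ belongs to $\D$, because $\Psi_t$ preserves volume. Therefore $A_w=\langle2Dw\rangle$, the pair $(Y,u+w)$ is a smooth motion, and
\begin{equation}
\label{eq:Aw}
\|A_w\|_*\le2\,|\supp w|^{1/2}\,\|\nabla w\|_0.
\end{equation}

By a \emph{step function} we mean a smooth nondecreasing function which equals $0$ near $(-\infty,0]$ and $1$ near $[1,\infty)$.

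\section{Time advancing scheme}
\label{se:time}

We now construct smooth motions which exist for all times, have a small residual, and almost satisfy the energy inequality. Each step of the scheme is a convex problem at a frozen configuration.

\begin{problem}
\label{pb:step}
Given a smooth embedding $X$ and $\delta,h>0$, find $v\in V$ which minimizes
\[
\tfrac12\|\nabla v\|_0^2+\delta\|Dv\|_\infty+F_X(S_hv),
\]
and set $u=S_hv$ and $M=\|Dv\|_\infty$.
\end{problem}

\begin{lemma}
\label{le:step}
Problem~\ref{pb:step} has a unique solution. The field $u$ is admissible, and
\begin{gather}
F_X(u)\le-\|\nabla u\|_0^2-\delta M,\qquad
\|A_u+F_X\circ S_h^2\|_*\le\delta,\label{eq:EL}\\
\|Du\|_\infty\le M,\qquad\|\nabla^2u\|_\infty\le CM/h.\label{eq:hess}
\end{gather}
Moreover, $M$ and $\|u\|_{C^1}$ are bounded in terms of $\delta$, an upper bound for $E(X)$ and a lower bound for $h$.
\end{lemma}

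\begin{proof}
We have $|F_X(S_hv)|\le Ch^{-3/2}E(X)\|\nabla v\|_0$. Thus the functional is strictly convex, lower semicontinuous, coercive, and finite at $0$. Comparing the minimizer $v$ with its multiples and with $v+t\varphi$, $\varphi\in\D$, we find
\[
\|\nabla v\|_0^2+\delta M+F_X(S_hv)=0,\qquad
\|A_v+F_X\circ S_h\|_*\le\delta.
\]
The identity gives the first part of~\eqref{eq:EL} and the last assertion. Since $A_u=A_v\circ S_h$, the inequality gives the second part of~\eqref{eq:EL} and, by Lemma~\ref{le:norm}(c), admissibility. Finally, \eqref{eq:hess} holds because second derivatives of $u$ are linear combinations of first derivatives of $Du=S_hDv$.
\end{proof}

In particular, by Lemma~\ref{le:norm}(a), for every smooth embedding there are admissible fields with arbitrarily small residual.

\begin{proposition}
\label{pr:scheme}
Let $\delta>0$, let $X_*$ be a smooth embedding, and let $u_*$ be admissible with $\|\Res(X_*,u_*)\|_*\le\delta$. Then there is a smooth motion on $[0,\infty)$, with $X(0)=X_*$ and $u=u_*$ near $t=0$, such that for all $t$
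\[
\|\Res(X(t),u(t))\|_*\le2\delta,\qquad
E(X(t))+\int_0^t\|\nabla u\|_0^2\le E_*:=E(X_*)+\delta.
\]
\end{proposition}

\begin{proof}
The scheme has parameters $\lambda>1$, $h_0>0$ and $\tau>0$, of which $\tau$ is chosen last. Let $t_n=n\tau$, $u^{-1}=u_*$, and $\chi_n(t)=\chi((t-t_n)/\tau)$ for a step function $\chi$. Once $X(t_n)$ and $h_n=h(t_n)$ are known, Problem~\ref{pb:step} provides $v^n$, $u^n$ and $M_n$. On $[t_n,t_{n+1}]$ we set
\[
\gathered
u=(1-\chi_n)u^{n-1}+\chi_nu^n,\qquad m=(1-\chi_n)M_{n-1}+\chi_nM_n,\\
h(t)=h_0\exp\Big(-\lambda\int_0^tm\Big),
\endgathered
\]
except that $m=0$ in the first step, and we move $X$ with the flow of $u$. This defines a smooth motion on $[0,\infty)$.

We show by induction that, if $\tau$ is small,
\begin{equation}
\label{eq:induct}
E(X(t))+\int_0^t\Big(\|\nabla u\|_0^2+\frac\delta2m\Big)\le E_*\qquad\text{for }t\le t_n.
\end{equation}
This holds for $n=1$, since $u^{-1}$ and $u^0$ do not depend on $\tau$. If it holds for some $n$, then $h_i\ge h_0\exp(-2\lambda E_*/\delta)$ for $0\le i\le n$. By Lemma~\ref{le:step}, $M_i$ and $\|u^i\|_{C^1}$ are bounded independently of $i$, $n$ and $\tau$. Hence $E(X)\le2E_*$ up to $t_{n+1}$, for $\tau$ small independently of $n$. Let $t\in[t_n,t_{n+1}]$ and $i\in\{n-1,n\}$. Differentiating in time
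\[
F_{X}(S_{h_i}\varphi)=\int_\B\nabla_sX\nabla_sX^\top:(S_{h_i}D\varphi)(X)
\]
and reducing $\tau$, we obtain for every $\varphi\in V$ with $D\varphi$ bounded
\begin{equation}
\label{eq:freeze}
|(F_{X(t)}-F_{X(t_i)})(S_{h_i}\varphi)|\le C\tau\|D\varphi\|_\infty
\le\frac\delta2\|D\varphi\|_\infty,\qquad h_i\le2h(t).
\end{equation}
The same is true for $n=i=0$. With $\varphi=v^i$, \eqref{eq:EL} gives
\[
F_{X(t)}(u^i)\le-\|\nabla u^i\|_0^2-\frac\delta2M_i.
\]
By~\eqref{eq:dE} and convexity, \eqref{eq:induct} extends up to $t_{n+1}$.

Next we estimate $b(t)=h(t)\|\Delta_sX(t)\|_{L^1(\B)}$. Applying $\Delta_s$ to $\partial_tX=u(X,t)$ and multiplying by $\Delta_sX$, we get
\[
\partial_t|\Delta_sX|\le\|Du\|_\infty|\Delta_sX|+\|\nabla^2u\|_\infty|\nabla_sX|^2.
\]
Since $h$ is nonincreasing, \eqref{eq:hess} implies
\[
b'\le m\,\big((1-\lambda)b+C_2E_*\big)\qquad\text{for a.e. }t>\tau,
\]
with a universal constant $C_2$. On $[0,\tau]$ the map $X(t)$ is close to $X_*$ in $C^2$. Therefore
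\[
b(t)\le\max\Big\{h_0\big(\|\Delta_sX_*\|_{L^1(\B)}+1\big),\frac{C_2E_*}{\lambda-1}\Big\}\qquad\forall t\ge0,
\]
and we fix $\lambda$ and $h_0$ so that the right hand side is at most $\delta/(4C_1)$. For $t$ and $i\ge0$ as above, \eqref{eq:EL}, \eqref{eq:freeze} and Lemma~\ref{le:norm}(a) yield
\[
\|\Res(X(t),u^i)\|_*\le\delta+\frac\delta2+2C_1b(t)\le2\delta.
\]
For $i=-1$ and $t\le\tau$ the bound $2\delta$ follows from Lemma~\ref{le:norm}(b). Since $u(t)$ is a convex combination of these fields, the proof is complete.
\end{proof}

\section{Tangential sliding}
\label{se:slide}

Proposition~\ref{pr:scheme} leads to a subsolution only if some energy is available to pay for the residual. In this section we obtain that energy from Assumption~\ref{ass}.

Near the point given by the assumption we write $X_0(\B)$ as a graph and flatten it by a shear. This gives a volume preserving chart $G$, defined near $0\in\RE^3$, in which the membrane is the plane $y_3=0$. We can arrange that $\Delta_sX_0\cdot\partial_1G>0$ there. Let $\psi=\psi_0^2$ with $\psi_0\in C_c^\infty(\RE^2)$, where $\{\psi>0\}$ is a disc centered at $0$, of radius less than one and compactly contained in the chart.

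If $\sigma$ is a diffeomorphism of the plane which is the identity outside this disc, we denote by $X_0^\sigma$ the embedding equal to $G\circ\sigma\circ G^{-1}\circ X_0$ in the chart and to $X_0$ elsewhere. Let $\Phi_\kappa$ be the flow of $\psi\e_1$, and let $Z_\kappa=X_0^{\Phi_\kappa}$. The derivative of $E(Z_\kappa)$ at $\kappa=0$ is $-\int_\B\psi\,\Delta_sX_0\cdot\partial_1G<0$. Hence there is $c_0>0$ such that, for small $\kappa\ge0$,
\begin{equation}
\label{eq:gain}
E(Z_\kappa)\le E(X_0)-c_0\kappa,\qquad\|Z_\kappa-X_0\|_{0,\B}\ge c_0\kappa.
\end{equation}

\subsection{Compression waves}
We shall pass from $Z_\kappa$ to $Z_{\kappa+\eps}$ by a wave concentrated near a moving line $y_1=a$. Its profile is chosen first.

\begin{lemma}
\label{le:profile}
Let $\eps\in(0,1]$ and $\eta>0$. There is a smooth even function $k\ge0$, supported in $[-1,1]$ and with integral one, such that
\[
v_a=\frac{z_a}{1+z_a},\qquad z_a(y)=\eps\psi(y)k(y_1-a),
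\]
satisfies $\|v_a\|_{H^{1/2}(\RE^2)}\le\eta$ for all $a\in\RE$.
\end{lemma}

\begin{proof}
For small $\gamma>0$ let $\nu=\exp(-\gamma^{-2})$ and
\[
k_0(\varrho)=\frac\nu{\varrho^2+\nu^2}+\gamma(\varrho^2+\nu^2)^{-\gamma/2},\qquad
q(\varrho)=-\frac{\varrho k_0'(\varrho)}{k_0(\varrho)}.
\]
The first term of $k_0$ contributes at most twice its value to $-\varrho k_0'$, and the second one at most $\gamma$ times its value. On $[\nu^{1/4},1]$ the first term is at most $\nu^{1/2}$, hence at most $\gamma$ times the second. Thus $0<q\le2$ for $\varrho>0$, and $q\le3\gamma$ on $[\nu^{1/4},1]$. Furthermore, as $\gamma\to0$,
\begin{equation}
\label{eq:k0}
\int_0^1k_0\,\varrho\,d\varrho\to0,\qquad
\Lambda:=k_0(\nu^{1/4})\ge\gamma\,2^{-\gamma/2}e^{1/(4\gamma)}\to\infty.
\end{equation}
Fix an even cutoff $\beta$, supported in $[-1,1]$ and equal to $1$ near $0$. We take $k=c\beta^2k_0$, where the normalizing constant $c$ tends to $1/\pi$.

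Put $\varrho=|(y_1-a,y_3)|$. Then $v_a$ is the trace on $y_3=0$ of
\[
U=P\big(\omega\sqrt{k_0(\varrho)}\big),\qquad P(\zeta)=\frac{\zeta^2}{1+\zeta^2},\qquad
\omega=\sqrt{c\eps}\,\psi_0(y_1,y_2)\beta(\varrho).
\]
This function is supported in $\{\varrho\le1,\ |y_2|\le1\}$, and $\omega$ is Lipschitz uniformly in $\gamma$ and $a$. Both $P$ and $Q(\zeta)=\zeta P'(\zeta)/2=\zeta^2/(1+\zeta^2)^2$ are Lipschitz. With $\omega_0=\omega(a,y_2,0)$ we therefore have
\[
|U|+|\nabla U|\le C\sqrt{k_0}+Q(\omega\sqrt{k_0})\frac q\varrho
\le C\sqrt{k_0}+Q(\omega_0\sqrt{k_0})\frac q\varrho.
\]
By~\eqref{eq:k0}, the first term tends to zero in $L^2$ of that set. The second one vanishes if $\omega_0=0$. Otherwise we substitute $p=\omega_0^2k_0(\varrho)$, so that $dp/p=-q\,d\varrho/\varrho$, and obtain
\[
\int_0^1Q^2q^2\,\frac{d\varrho}\varrho
\le3\gamma\int_0^\infty\frac{p\,dp}{(1+p)^4}+2\int_{\omega_0^2\Lambda}^\infty\frac{p\,dp}{(1+p)^4}
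\le\gamma+\frac1{(1+c\eps\Lambda\psi(a,y_2))^2}.
\]
The integral of the last expression over $\{y_2:\psi(a,y_2)>0\}$ tends to zero uniformly in $a$. Indeed, the set where $\psi$ is positive and small lies in a thin annulus, whose sections by lines are uniformly short. Hence $\sup_a\|U\|_{H^1(\RE^3)}\to0$, and the trace theorem concludes the proof.
\end{proof}

\begin{lemma}
\label{le:wave}
Let $0\le\kappa<\kappa+\eps\le1$ and $\eta>0$. There are embeddings $Y_a$ and fields $w_a\in\D$ supported in a fixed ball, both smooth in $a\in[-2,2]$, such that $Y_{-2}=Z_\kappa$, $Y_2=Z_{\kappa+\eps}$, $\partial_aY_a=w_a(Y_a)$, and
\[
\|\nabla w_a\|_0\le\eta,\qquad
|\Sigma_{Y_a}-\Sigma_{Z_\kappa}|\le C\eps,\qquad
\sup_{s\in\B}\int_{-2}^2|\partial_aY_a(s)|\,da\le C\eps.
\]
The constant $C$ does not depend on $\kappa$, $\eps$, $\eta$.
\end{lemma}

\begin{proof}
Take $k$ from Lemma~\ref{le:profile}, let $K(x)=\int_{-\infty}^xk$, and define on the plane
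\[
\xi_a(y)=\Phi_{-\kappa'}(y),\qquad\kappa'=\kappa+\eps K(a-y_1).
\]
Let $\mathsf A=(\nabla\Phi_{-\kappa'})(y)$, the gradient being taken at fixed $\kappa'$. A flow preserves its own generator, so that $\psi(\xi_a)\e_1=\psi\,\mathsf A\e_1$. It follows that
\[
\nabla\xi_a=\mathsf A\,\mathrm{diag}(1+z_a,1),\qquad\partial_a\xi_a=-z_a\mathsf A\e_1.
\]
Thus $\xi_a$ preserves $y_2$, has positive derivative in $y_1$, and is the identity outside the disc. Its inverse $\sigma_a$ is smooth and satisfies $\partial_a\sigma_a=v_a(\sigma_a)\e_1$, $\sigma_{-2}=\Phi_\kappa$ and $\sigma_2=\Phi_{\kappa+\eps}$. We set $Y_a=X_0^{\sigma_a}$. Since $v_a\ge0$, every point moves monotonically in the chart, which proves the last estimate.

Use $G^{-1}\circ X_0$ as coordinates on $\B$, and let $\mathsf g$ be the inverse of the metric multiplied by the area element. In the chart, $\Sigma_{Y_a}$ has density
\[
\mathsf N=(\det\nabla\xi_a)\,(\nabla\xi_a)^{-1}\mathsf g(\xi_a)(\nabla\xi_a)^{-\top}.
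\]
The corresponding density $\mathsf N^\kappa(y)$ of $\Sigma_{Z_\kappa}$ is smooth in $(\kappa,y)$, and the formula for $\nabla\xi_a$ gives
\[
\mathsf N_{11}=\frac{\mathsf N^{\kappa'}_{11}}{1+z_a},\qquad
\mathsf N_{12}=\mathsf N^{\kappa'}_{12},\qquad
\mathsf N_{22}=(1+z_a)\mathsf N^{\kappa'}_{22}.
\]
Hence $|\mathsf N-\mathsf N^\kappa|\le C(z_a+\eps)$ on the disc. As $\int z_a\,dy\le C\eps$, the second estimate follows.

It remains to extend $v_a\e_1$ to the fluid. Define $\Omega_a$ through its Fourier transform in $(y_1,y_2)$ by
\[
\hat\Omega_a(\zeta,y_3)=y_3\,e^{-(1+|\zeta|^2)y_3^2}\,\hat v_a(\zeta).
\]
Then $\Omega_a=0$ and $\partial_3\Omega_a=v_a$ on $y_3=0$, and $\|\Omega_a\|_{H^2}\le C\|v_a\|_{H^{1/2}}$ by Plancherel's theorem. These properties survive multiplication by a fixed cutoff, supported in the chart and equal to $1$ near the closed disc. After this multiplication, $w_a=G_*(\partial_3\Omega_a,0,-\partial_1\Omega_a)$ belongs to $\D$ and moves $Y_a$. Its gradient is as small as we wish by Lemma~\ref{le:profile}.
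\end{proof}

\subsection{Construction of subsolutions}
We let infinitely many waves accumulate at $t=0$. Each of them is paid for by the energy which the earlier ones have saved.

\begin{proposition}
\label{pr:sub}
Let $X_0$ be a smooth embedding.
\begin{enumerate}[\rm(i)]
\item Under Assumption~\ref{ass} there is $d>0$ with the following property. For every $T>0$, Problem~\ref{pb:sub} with $e\equiv E(X_0)$ has a solution such that $\|X(t)-X_0\|_{0,\B}\ge2d$ for some $t<T$.
\item In any case, for every $\eps>0$, Problem~\ref{pb:sub} has a solution for some nondecreasing $e\le E(X_0)+\eps$ which is constant on $[\eps,\infty)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with (i). Let $j_0$ be a large integer. For $j\ge j_0$ put $Z^j=Z_{1/j}$ and choose an admissible $u_j$ with $\|\Res(Z^j,u_j)\|_*\le j^{-2}$. Given times $t_j\downarrow0$ with $t_{j_0}<\min\{1,T\}$, let $\chi_j$ be a step function rescaled to $I_j=[t_{j+1},t_j]$, and set
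\[
\bar u=(1-\chi_j)u_{j+1}+\chi_ju_j\qquad\text{on }I_j.
\]
We take the intervals so short that every $C^n$ norm of $\bar u$ is integrable on $(0,t_{j_0})$. Then $\bar u$ has a flow $\Psi_t$ with $\Psi_0=\mathrm{id}$. By shortening them further and using Lemma~\ref{le:norm}(b), we ensure that
\begin{equation}
\label{eq:short}
\|\Psi_t-\mathrm{id}\|_{C^2}+\tn{\Sigma_{\Psi_t\circ Z^j}-\Sigma_{Z^j}}
+\int_0^t\|\nabla\bar u\|_0^2\le j^{-2}\qquad\text{for }t\le t_j.
\end{equation}

On $I_j$ we apply Lemma~\ref{le:wave} with $\kappa=1/(j+1)$ and $\eps=1/(j(j+1))$, and with $a(t)=4\chi_j(t)-2$ we define
\[
X=\Psi_t\circ Y_{a(t)},\qquad u=\bar u+w,\qquad w=a'(t)\,(\Psi_t)_*w_{a(t)}.
\]
The parameter $\eta$ is chosen after $I_j$, in such a way that $\|\nabla w\|_0+\|A_w\|_*\le j^{-2}$ (see~\eqref{eq:Aw}). The pieces join into a smooth motion on $(0,t_{j_0}]$. By the last estimate of Lemma~\ref{le:wave}, $\partial_tX$ is integrable and $X(t)\to X_0$ uniformly as $t\to0$.

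Composition with $\Psi_t$ acts on stresses by a uniformly bounded linear map. Hence Lemma~\ref{le:wave} and~\eqref{eq:short} give, for $t\in I_j$,
\[
\tn{\Sigma_{X(t)}-\Sigma_{Z^j}}+\tn{\Sigma_{X(t)}-\Sigma_{Z^{j+1}}}\le Cj^{-2}.
\]
Together with~\eqref{eq:gain}, this implies
\begin{equation}
\label{eq:layer}
r(t)\le C_3j^{-2},\qquad g(t)\ge c_0j^{-1}-C_3j^{-2}\qquad\text{for }t\in I_j,
\end{equation}
where $C_3$ does not depend on $j$, $j_0$ or the intervals. From time $t_{j_0}$ on, we continue the motion by Proposition~\ref{pr:scheme} with $\delta=C_3j_0^{-2}$. Then $r\le2\delta$ and $g\ge c_0/j_0-2\delta$ for all later times. Thus~\eqref{eq:sub} holds if $j_0$ is large, independently of $T$. Finally,
\[
\|X(t_{j_0})-X_0\|_{0,\B}\ge c_0j_0^{-1}-Cj_0^{-2}=:2d>0.
\]

For (ii) we repeat the construction without waves, that is with $Z^j=Y_a=X_0$ and $w=0$. We take $e$ linear on each $I_j$, with $e(t_j)=E(X_0)+1/j$, and constant after $t_{j_0}$. Then~\eqref{eq:layer} holds with $c_0=1/2$, and it suffices to choose $j_0$ large and $t_{j_0}\le\eps$.
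\end{proof}

\section{Realization of a stress by thin spikes}
\label{se:spikes}

In this section we show that a small portion of the membrane can reproduce any positive semidefinite stress in the fluid, with almost no additional dissipation.

\begin{proposition}
\label{pr:spikes}
Let $(X,u)$ be a smooth motion on $(0,\infty)$, let $J\subset(0,\infty)$ be a compact interval, and let $R$ be a continuous symmetric positive semidefinite field with compact support in $\RE^3\times\mathring J$. For every $\eps>0$ there are a smooth motion $(Y,u+w)$ and a set $\mathcal U\subset\B$ of measure at most $\eps$ such that $Y=X$ outside $\mathcal U\times J$, $w=0$ for $t\notin J$, and at every time
\begin{gather}
\tn{\Sigma_Y-\Sigma_X-R}\le\eps,\qquad
\|\nabla_s(Y-X)\|_{0,\B}^2\le\int\tr R+\eps,\label{eq:sp1}\\
\|\nabla w\|_0+\|A_w\|_*+\|Y-X\|_{0,\B}+\|\partial_t(Y-X)\|_{0,\B}\le\eps.\label{eq:sp2}
\end{gather}
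\end{proposition}

\begin{proof}
Let $t_0=\min J$, let $\Psi_t$ be the flow of $u$ with $\Psi_{t_0}=\mathrm{id}$, and let $\Gamma=X(\B,t_0)$. We perturb the fixed surface $\Gamma$ and then compose with $\Psi_t$, as in Section~\ref{se:relax}. All estimates below are uniform in $t\in J$.

\emph{Step 1: reduction to segments.}
For a segment $\sigma$, parametrized by arc length, let $\Sigma^\sigma(t)$ be the stress of the map $\Psi_t|_\sigma$. Its mass is at most a constant times the length of $\sigma$. By Lemma~\ref{le:norm}(b), it depends continuously on $t$ and on the endpoints with respect to $\tn\cdot$.

The field $(\nabla\Psi_t)^{-1}(R\circ\Psi_t)(\nabla\Psi_t)^{-\top}$ is positive semidefinite. By a partition of unity in time, simple functions in space and the spectral theorem, it can be approximated in $C(J;L^1)$ by finite sums of terms $a(t)\mathbf 1_Q\,n\otimes n$. Here $0\le a\in C_c^\infty(\mathring J)$, $n$ is a unit vector, and $Q$ is a box with an edge parallel to $n$. Each box is a union of segments parallel to $n$, and we replace the integral over its base by a Riemann sum. This gives finitely many segments $\sigma_i$ and functions $0\le a_i\in C_c^\infty(\mathring J)$ with
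\begin{equation}
\label{eq:truss}
\tn{R(t)-\textstyle\sum_ia_i(t)\Sigma^{\sigma_i}(t)}<\eps/4.
\end{equation}
After generic small translations, the $\sigma_i$ are disjoint and, by Fubini's theorem, each meets $\Gamma$ in a set of zero length.

We fix $\theta,\alpha\in C_c^\infty(\mathring J;[0,1])$, with $\theta=1$ on the supports of the $a_i$ and $\alpha=1$ near the support of $\theta$. Three small parameters $\eta$, $\ell_0$, $\rho$ will be chosen, in this order. Let $\chi$ be a step function with $\int_0^1|\chi'^2-\chi'|\le\eta$. We remove from the segments a set of total length at most $\eta$, so that what remains is a finite union of disjoint closed \emph{pieces}, which avoid $\Gamma$ and have length at most $\ell_0$. This changes the sum in~\eqref{eq:truss} by $O(\eta)$.

\emph{Step 2: the limiting shape of a spike.}
Finitely many disjoint arcs do not disconnect a domain of $\RE^3$. We can therefore choose, one after the other, disjoint smooth simple arcs, one for each piece, which start orthogonally from $\Gamma$, do not meet $\Gamma$ again, and end by running along the piece.

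Consider a piece $\sigma\subset\sigma_i$ of length $\ell$. We parametrize its arc by length as $c:[0,L+\ell]\to\RE^3$, so that $\sigma=c([L,L+\ell])$. Near $\{0\}\times[0,L+\ell]\subset\RE^2\times\RE$ there is a volume preserving chart $G(y,z)$ such that $G(0,z)=c(z)$, $\nabla G$ is orthogonal on the axis, and $\Gamma$ corresponds to $z=0$. To obtain it, take tubular coordinates, reparametrize $y_1$ to make the Jacobian one, and flatten $\Gamma$ by a shear in $z$. We take the charts of different pieces with disjoint images.

Use $y$ as a coordinate on $\B$ near the foot of the arc. Let $\mathsf g$ be the inverse metric multiplied by the area element, and put $\mu=\frac12\tr\mathsf g(0)$. Since $\det\mathsf g=1$, we have $\mu\ge1$. With $T(t)=a_i(t)+\eta$ we define
\[
H(y,t)=\theta(t)\,\ell\,\chi(p),\qquad p=\frac{T(t)}{2\pi\mu\ell}\log\frac1{|y|}.
\]
This is a smooth radial function supported in the unit disc. We have
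\[
\partial_tH=\ell\,\big(\theta'\chi(p)+\theta\,(T'/T)\,p\chi'(p)\big),
\]
and for any function $\phi$ of $p$
\[
\int|\nabla_y\phi(p)|^2\,dy=\frac T{\mu\ell}\int\phi'(p)^2\,dp.
\]
Consequently
\begin{equation}
\label{eq:Ht}
\int|\nabla_y\partial_tH|^2\,dy\le C_\eta\,\ell,
\end{equation}
where $C_\eta$ does not depend on $\ell_0$ or on the arcs.

Let $\Sigma'(t)$ be the stress of the map $y\mapsto\Psi_t(c(\alpha L+H(y,t)))$ on the unit disc, with the metric frozen at $y=0$. Put $\gamma(z)=\Psi_t(c(L+z))$ and $\Pi(z)=\gamma'(z)\otimes\gamma'(z)\,\delta_{\gamma(z)}$. The mean of $\mathsf g(0)\nabla H\cdot\nabla H$ over circles is $\mu|\nabla H|^2$, so that
\[
\Sigma'(t)=\theta^2T\ell\int_0^1\chi'^2\,\Pi(\theta\ell\chi)\,dp,\qquad\text{while}\qquad
\Sigma^\sigma(t)=\ell\int_0^1\chi'\,\Pi(\ell\chi)\,dp.
\]
At each time either $\theta=1$, or else $a_i=0$ and $T=\eta$. In both cases
\begin{equation}
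\label{eq:cable}
|\Sigma'(t)-a_i(t)\Sigma^\sigma(t)|\le C\eta\ell,
\end{equation}
with $C$ independent of $\eta$, $\ell_0$ and the arcs.

\emph{Step 3: the flow which produces the spike.}
Fix a radial function $b\in C_c^\infty(\{1/2<|y|<1\})$ with integral one, and set
\[
\aligned
f_1(y,t)&=\alpha(t)L\,\Big[\chi\Big(\frac{\log|y|}{\log\rho}-2\Big)-c_1b(y/\rho)\Big],\\
f_2(y,t)&=H(y/\rho^4,t)-c_2(t)\,b(y/\rho^3).
\endaligned
\]
The coefficients are chosen so that $f_1$ and $f_2$ have zero mean in $y$. Then $c_1$, $c_2$ and $c_2'$ are $O(\rho^2)$. The first function equals $\alpha L$ for $|y|\le\rho^3$ and carries this small disc to the piece, where the second one stretches it along $\sigma$. Both are supported in $|y|\le\rho$ and are bounded, together with their time derivatives, independently of $\rho$. Moreover
\begin{equation}
\label{eq:access}
\int\big(|\nabla_yf_1|^2+|\nabla_y\partial_tf_1|^2\big)\,dy=O(1/|\log\rho|).
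\end{equation}

Let $\zeta_1(z),\zeta_2(z)\in[0,1]$ be cutoffs supported in the range of the chart, equal to $1$ near $[0,L+\ell]$ and near $[L,L+\ell]$ respectively, with $|\supp\zeta_2|\le2\ell$. For $j=1,2$ define
\[
W_j(y,t)=y\int_0^1\partial_tf_j(\lambda y,t)\,\lambda\,d\lambda,\qquad
\hat w_j=\big(-\zeta_j'W_j,\ \zeta_j\,\partial_tf_j\big).
\]
Since $\div_yW_j=\partial_tf_j$, these fields are divergence free. Since $f_j$ is radial with zero mean, $W_j$ vanishes for $|y|\ge\rho$, and $|\nabla W_j|\le C\sup|\partial_tf_j|$. Thus $\hat w_j$ is supported in a set of volume $O(\rho^2)$. Its components and their first derivatives are bounded independently of $\rho$, with the exception of $\zeta_j\nabla_y\partial_tf_j$.

For small $\rho$, on the graph $z=f_1+f_2$ we have $\hat w_1+\hat w_2=(0,\partial_t(f_1+f_2))$. Indeed, the graph stays where $\zeta_1\equiv1$. The field $\hat w_2$ vanishes unless $|y|\le\rho^3$ and $\alpha=1$, and in that case the graph lies where $\zeta_2\equiv1$. Hence the flow of $\hat w_1+\hat w_2$ carries $(y,0)$ to $(y,f_1+f_2)$. We define
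\[
Y=\Psi_t\big(G(y,f_1+f_2)\big),\qquad w=(\Psi_t\circ G)_*(\hat w_1+\hat w_2)
\]
for every piece, and $Y=X$, $w=0$ elsewhere. Then $(Y,u+w)$ is a smooth motion, and $\mathcal U$ is the union of the discs $|y|\le\rho$.

\emph{Step 4: the limit $\rho\to0$.}
The measure of $\mathcal U$ and the last two terms in~\eqref{eq:sp2} tend to zero. We use~\eqref{eq:Ht}, \eqref{eq:access}, the scale invariance of the Dirichlet integral in the plane, and the orthogonality of $\nabla G$ on the axis, to get
\[
\limsup_{\rho\to0}\,\sup_t\|\nabla w\|_0^2\le C_\eta'\sum_{\text{pieces}}\ell^2\le C_\eta''\,\ell_0.
\]
By~\eqref{eq:Aw} we also have $\|A_w\|_*\to0$.

The energy of $X$ on $\mathcal U$ tends to zero. So does that of $Y$ on the annuli $\rho^4\le|y|\le\rho$, by~\eqref{eq:access} and the bound on $c_2$. We rescale the inner disc to unit size, which leaves the stress unchanged because the dimension is two. There $Y$ becomes $\Psi_t(G(\rho^4y,\alpha L+H))$. This map converges in $C^2$ to the one which defines $\Sigma'$, and the rescaled metric converges in $C^1$. By Lemma~\ref{le:norm}(b) and the compactness of $J$,
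\[
\tn{\Sigma_Y-\Sigma_X-\textstyle\sum_{\text{pieces}}\Sigma'}\to0,\qquad
\|\nabla_s(Y-X)\|_{0,\B}^2-2\big(E(Y)-E(X)\big)\to0,
\]
uniformly in $t$. In view of~\eqref{eq:truss} and~\eqref{eq:cable}, we obtain~\eqref{eq:sp1} and~\eqref{eq:sp2} by choosing first $\eta$, then $\ell_0$, and then $\rho$ small enough.
\end{proof}

\section{Existence and nonuniqueness}
\label{se:main}

We can now remove the residual by iterating Proposition~\ref{pr:spikes}.

\begin{proposition}
\label{pr:iter}
Let $(X_1,u_1)$ solve Problem~\ref{pb:sub} and let $d>0$. Then Problem~\ref{pb:weak} has a solution such that, for every $t\ge0$,
\[
\|X(t)-X_1(t)\|_{0,\B}\le d,\qquad E(X(t))+\int_0^t\|\nabla u\|_0^2=e(t).
\]
Moreover $u\in C((0,\infty);V)$, $X\in C^1((0,\infty);L^2(\B)^3)$, and~\eqref{eq:stokes}--\eqref{eq:noslip} hold for every $t>0$.
\end{proposition}

\begin{proof}
Suppose that a subsolution $(X_k,u_k)$ is given, with associated functions $g_k$ and $r_k$. Let $\omega:(0,\infty)\to[0,1/2]$ be continuous, equal to $1/2$ on $[1/k,k]$, and supported in the interior of a compact interval $J\subset(0,\infty)$. Let $\eps>0$ be small. By Lemma~\ref{le:norm}(d) and a partition of unity in time, there is a continuous symmetric field $R_0$, compactly supported in space, such that on $J$
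\[
\|\Res(X_k,u_k)+\langle R_0\rangle\|_*\le\eps,\qquad\|R_0\|_{L^1}\le r_k+\eps.
\]
The field $R_1(x,t)=R_0(x,t)+|R_0(x,t)|\,\mathbb I$ is positive semidefinite, and by~\eqref{eq:sub}
\[
\frac12\int\tr R_1\le\frac{\sqrt3+3}2\,(r_k+\eps)\le g_k\qquad\text{on }J.
\]
We add to $R_1$ a nonnegative, continuous, compactly supported multiple of $\mathbb I$, so that $\frac12\int\tr R_1=g_k$ on $J$. Multiples of $\mathbb I$ act trivially on $\D$, hence $\langle R_1\rangle=\langle R_0\rangle$.

Let $(X_{k+1},u_{k+1})$ and $\mathcal U_k$ be given by Proposition~\ref{pr:spikes} with $R=\omega R_1$. Nothing changes before $J$, and for $t\ge\min J$
\[
r_{k+1}\le(1-\omega)r_k+C_k\eps,\qquad|g_{k+1}-(1-\omega)g_k|\le C_k\eps,
\]
with $C_k$ independent of $\eps$. Therefore~\eqref{eq:sub} is preserved for small $\eps$, and we have a new subsolution. We choose $\eps=\eps_k$ such that, in addition, $(1+C_k+|J|)\eps_k\le2^{-k}\min\{1,d\}$.

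On $[1/k,k]$ we have $g_{k+1}\le g_k/2+2^{-k}$. It follows that $3r_k\le g_k\le Ck2^{-k}$ on every compact subset of $(0,\infty)$. By~\eqref{eq:sp1},
\[
\|\nabla_s(X_{k+1}-X_k)\|_{0,\B}^2\le g_k+2^{-k}.
\]
Together with~\eqref{eq:sp2}, this shows that $X_k$ converges to some $X$ in $H^1(\B)$, locally uniformly in $t>0$. Also by~\eqref{eq:sp2}, $X_k-X_1$ converges in $C^1([0,\infty);L^2(\B))$ to a limit which vanishes at $t=0$ and is bounded by $d$, while $u_k-u_1$ converges in $C([0,\infty);V)\cap L^2(0,\infty;V)$. Let $u$ be the limit of $u_k$.

Since $r_k\to0$ and $g_k\to0$, strong convergence gives~\eqref{eq:stokes} and the energy balance for every $t>0$. As $t\to0$ we have $X(t)\to X_0$ in $L^2(\B)$ and $E(X(t))\to e(0)=E(X_0)$. Hence $X$ is continuous in $H^1(\B)$ at $t=0$ as well.

It remains to check~\eqref{eq:noslip}. The sets $\B_k=\B\setminus\bigcup_{j\ge k}\mathcal U_j$ increase to a set of full measure. For $s\in\B_k$ and $j\ge k$ we have $X_j(s,\cdot)=X_k(s,\cdot)=X(s,\cdot)$, and so
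\begin{equation}
\label{eq:frozen}
u_j(X_k(s,t),t)=\partial_tX(s,t).
\end{equation}
We use the following standard fact (see~\cite[Sections~4.7 and~4.8]{EG}). If smooth functions converge in $H^1_{\rm loc}(\RE^3)$, then there is a set of zero capacity, hence of zero area, outside which every point is a Lebesgue point of the limit and a subsequence converges to the Lebesgue value. We apply this to $u_j(t)$ for fixed $t>0$. Since $X_k(t)$ is a smooth embedding, the preimage of the exceptional set is negligible in $\B$. Letting $j\to\infty$ in~\eqref{eq:frozen}, we obtain~\eqref{eq:noslip} almost everywhere on each $\B_k$.
\end{proof}

\begin{thm}
\label{th:main}
Let $X_0:\B\to\RE^3$ be any smooth embedding.
\begin{enumerate}[\rm(i)]
\item If Assumption~\ref{ass} holds, then Problem~\ref{pb:weak} has solutions which satisfy the energy identity~\eqref{eq:energy} for every $t\ge0$. For every $T>0$, infinitely many of them are distinct on $[0,T]$.
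\item Without Assumption~\ref{ass}, for every $\eps>0$ Problem~\ref{pb:weak} has a solution for which the left hand side of~\eqref{eq:energy} stays between $E(X_0)$ and $E(X_0)+\eps$, and is constant for $t\ge\eps$.
\end{enumerate}
\end{thm}

\begin{proof}
In both cases existence follows from Propositions~\ref{pr:sub} and~\ref{pr:iter}. In case (i), with the constant $d$ of Proposition~\ref{pr:sub}, we find for every $T'>0$ a solution such that $\|X(t)-X_0\|_{0,\B}\ge d$ at some time $t<T'$. Hence the family of solutions is not equicontinuous at $t=0$. Each of its members is continuous, so that their restrictions to $[0,T]$ cannot form a finite set.
\end{proof}

\begin{remark}
When $\B$ is the unit sphere, every smooth embedding generates a unique local classical solution~\cite{GKMS}. If $X_0$ is not conformal, Theorem~\ref{th:main} provides, for every $T>0$, weak solutions which satisfy~\eqref{eq:energy} and differ from it before time $T$.
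\end{remark}

\section{Conclusions}

We have constructed global weak solutions of the three dimensional Hookean Peskin problem for all smooth embedded data. Under Assumption~\ref{ass} they satisfy the energy identity and are not unique, so that the energy balance does not select the classical solution. When the initial force is everywhere normal we only obtain an arbitrarily small gain of energy, and we do not know whether it can always be removed.

For positive times the solutions coincide with a smooth family of embeddings outside a set of material points of arbitrarily small measure. We do not claim that $X(t)$ is continuous on $\B$, and our results say nothing about the formation of singularities in classical solutions.

\end{document}
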